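\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\plog}{polylog}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\tilde O}
\newcommand{\degsample}{\texttt{DegreeSample}}
\newcommand{\refine}{\texttt{RefinePotentials}}
\newcommand{\learn}{\texttt{LearnSpanner}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Tight Pass Bounds for Approximate Shortest Paths\\ and Spanners in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many passes are needed to approximate undirected shortest paths in the semi-streaming model. For all $k\ge1$ and $p\ge2$, we give a $p$-pass algorithm that uses $\tO(p\,n^{1+1/k})$ space and computes a $(1+O(k/p))$-approximate shortest path tree of a weighted graph, even when the stream contains deletions. In particular, $O(\frac1\epsilon\cdot\frac{\log n}{\log\log n})$ passes and $\tO(n/\epsilon)$ space give a $(1+\epsilon)$-approximation.

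The best previous bound, even without deletions, was $O(\frac1\epsilon(\frac{\log n}{\log\log n})^2)$ passes [AHS25]. Ours matches the lower bound of that paper for every constant $\epsilon$. More generally, it shows that the space needed for an $\alpha$-approximation in $p\ge2$ passes is $n^{1+\Theta(1/(\alpha p))}$, up to polylogarithmic factors, whenever $\alpha$ is bounded away from $1$.

We also show that a spanner with the optimal stretch $2k-1$ can be computed from a dynamic stream in $\tO(n^{1+1/k})$ space and a constant number of passes, independent of $k$, and that two passes give stretch $3k+2$. Previously, the first guarantee took $\lfloor k/2\rfloor+1$ passes, and two passes gave stretch exponential in $k$.

Our starting point is an $\ell_\infty$ counterpart of the single pass spectral sparsifier of [KLM$^+$14]. In one pass we find a sparse subgraph such that every function that is $1$-Lipschitz on it is $O(1)$-Lipschitz on all but $\tO(n)$ edges of the input.
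\end{abstract}

\section{Introduction}

\subsection{Multi-Pass Graph Streams}

A graph streaming algorithm reads the edges of an $n$-vertex graph in an arbitrary order, possibly several times, with too little memory to keep them all. It is a \emph{semi-streaming} algorithm if it uses $\tO(n)=O(n\plog n)$ space \cite{FKM05}. In a \emph{dynamic} stream, edges may be deleted as well as inserted.

For cuts and for spectral information, one pass is enough even in the dynamic model. Ahn, Guha, and McGregor recover a cut sparsifier from a linear sketch of size $\tO(n)$ \cite{AGM12}. Kapralov, Lee, Musco, Musco, and Sidford recover a spectral sparsifier \cite{KLM14}. If $\mathbf B$ is the incidence matrix of an unweighted graph, these two results approximate $\|\mathbf B\phi\|_1$ and $\|\mathbf B\phi\|_2$ for every vector $\phi$ of vertex potentials. Distances are governed by the third basic norm, $\|\mathbf B\phi\|_\infty$. For distances, additional passes provably help, and the question is how many are needed.

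\subsection{Streaming Distance Approximation}

\paragraph{Shortest paths.}
In one pass over an insertion-only stream, the best approximation ratio achievable in $\tO(n)$ space is $\Theta(\log n/\log\log n)$ \cite{FKM05,FKM08}. The paper that introduced the semi-streaming model already asked what can be gained from more passes \cite{FKM05}. For a $(1+\epsilon)$-approximation of single source shortest paths with constant $\epsilon$, hopsets give $n^{o(1)}$ passes \cite{HKN16}, and continuous optimization gives a large power of $\log n$ \cite{BFKL21,AJJ22}. The best known algorithm, due to Assadi, Hoppenworth, and Sundaresan, uses $O(k^2/\epsilon)$ passes and $\tO(n^{1+1/k}/\epsilon)$ space \cite{AHS25}. Building on \cite{GO16}, they also prove that any constant approximation in $\tO(n)$ space needs $\Omega(\log n/\log\log n)$ passes. This leaves a quadratic gap.

\paragraph{Spanners.}
A \emph{$\sigma$-spanner} is a subgraph that preserves all distances to within a factor $\sigma$, called its stretch. Every graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. This is optimal under the Erd\H os girth conjecture, and unconditionally up to a constant factor in the stretch. Without deletions, the greedy algorithm finds such a spanner of an unweighted graph in one pass.

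With deletions, all known algorithms with $\tO(n^{1+1/k})$ space lose either in stretch or in passes. Stretch $2k-1$ takes $k$ passes by the method of Baswana and Sen \cite{BS07,AGM12}, which was improved to $\lfloor k/2\rfloor+1$ passes \cite{FWY20,FKN21}. About $\log k$ passes give stretch $O(k^{\log_23})$ \cite{FKN21}, improving on \cite{AGM12}. Two passes give stretch $2^k$ \cite{KW14}, improved to $2^{(k+3)/2}-3$ \cite{FKN21}. Filtser, Kapralov, and Nouri single out as a central question whether the optimal size and stretch can be reached in fewer passes \cite{FKN21}.

In a single pass and $\tO(n)$ space, the best known stretch is $\tO(n^{2/3})$, obtained from the spectral sparsifier of \cite{KLM14}. It is conjectured to be nearly optimal \cite{FKN21}, and lower bounds for restricted families of sketches support this \cite{AKY22,CKL22}.

\subsection{Our Contribution}

Our main result closes the gap for shortest paths. Graphs are undirected, and weights are positive integers bounded by $\poly(n)$.

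\begin{theorem}[Main Result]\label{thm:main}
Let $k\ge1$ and $p\ge2$ be integers. There is a polynomial time algorithm that, given a source $s$, makes $p$ passes over a dynamic stream for a weighted graph $G$ and uses $\tO(p\,n^{1+1/k})$ space. With high probability it outputs a tree $T\subseteq G$ such that, for every vertex $v$,
\[
\dist_T(s,v)\le\Big(1+\frac{57k}{p}\Big)\dist_G(s,v).
\]
\end{theorem}

Thus $O(k/\epsilon)$ passes give a $(1+\epsilon)$-approximation. This is new even for unweighted graphs in insertion-only streams.

The lower bound of \cite[Result 2]{AHS25} says the following. If $\alpha\ge1$ and $\alpha p\le c_0\log n$ for a small constant $c_0$, then any $p$-pass algorithm that $\alpha$-approximates the distance between two given vertices, with large constant probability, needs $n^{1+\Omega(1/(\alpha p))}/\poly(p)$ space. It holds for unweighted graphs and insertion-only streams. To match it, take $k=\lfloor(\alpha-1)p/57\rfloor$ in Theorem~\ref{thm:main}, or store the whole graph if this is zero.

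\begin{corollary}\label{cor:tight}
Fix $\epsilon>0$, and let $\alpha\ge1+\epsilon$. Consider $\alpha$-approximate single source shortest paths in either insertion-only or dynamic streams.
\begin{enumerate}
\item For $p\ge2$ with $\alpha p\le c_0\log n$, the $p$-pass space complexity is $n^{1+\Theta(1/(\alpha p))}$, up to $\plog n$ factors.
\item The semi-streaming pass complexity is $\Theta\big(1+\frac{\log n}{\alpha\log\log n}\big)$.
\end{enumerate}
\end{corollary}

The first two passes of the algorithm compute a spanner, and they improve the two pass stretch from $2^{\Theta(k)}$ to $O(k)$.

\begin{theorem}[Two Pass Spanners]\label{thm:two}
For every integer $k\ge1$, a $(3k+2)$-spanner of an unweighted graph can be computed, with high probability, in two passes over a dynamic stream, $\tO(n^{1+1/k})$ space, and polynomial time.
\end{theorem}

With a constant number of further passes, we remove the loss in stretch entirely. This answers the question of \cite{FKN21}.

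\begin{theorem}[Optimal Spanners]\label{thm:opt}
For every integer $k\ge1$, a $(2k-1)$-spanner of an unweighted graph can be computed, with high probability, in at most $20$ passes over a dynamic stream and $\tO(n^{1+1/k})$ space.
\end{theorem}

The algorithm of Theorem~\ref{thm:opt} performs an exhaustive search between passes, which respects the space bound but takes exponential time. We do not know whether it can be made efficient, or whether two passes suffice for stretch $2k-1$. We also do not determine the best dependence of Theorem~\ref{thm:main} on $\epsilon$ as $\epsilon\to0$, and we do not optimize logarithmic factors in the space.

\paragraph{Relation to earlier techniques.}
The outer loop of Theorem~\ref{thm:main} samples edges, solves the problem on the sample, gives more weight to violated edges, and averages. It is taken from \cite{AHS25}, which builds on \cite{Ass24}. Reweighting violated constraints, and storing them when they are few, both go back to Clarkson \cite{Cla95}. Our new ingredient is a bound, valid for all potentials at once, on the number of edges that are violated by more than a constant factor.

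That bound is proved by clustering vertices according to their degrees. Such clusterings were used for constant round distributed spanners in \cite{DFKL21}. Fischer, Horowitz, and Oshman combined them with edge sampling to get $O(k)$-spanners in a constant number of rounds of massively parallel computation \cite{FHO22}. Theorem~\ref{thm:two} is a two pass streaming form of their idea, analyzed by the exposure argument of \cite{KKT95}. A related sampling statement for connectivity appears in \cite{HKT19}. Stretch $2k-1$ in a constant number of rounds is known in the congested clique \cite{CZ22}, where the machines together hold the whole graph. Theorem~\ref{thm:opt} uses a different method.

\subsection{Road Map}
\begin{description}
\item[Section \ref{sec:prelim}] Notation and sampling tools.
\item[Section \ref{sec:overview}] An informal account of the algorithms.
\item[Section \ref{sec:sssp}] Proofs of Theorems~\ref{thm:main} and~\ref{thm:two}, given a single pass sampling primitive.
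\item[Section \ref{sec:degree}] Construction and analysis of that primitive.
\item[Section \ref{sec:opt}] Proof of Theorem~\ref{thm:opt}.
\item[Section \ref{sec:ext}] Extensions to weighted spanners and to transshipment.
\end{description}

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Graphs and Potentials}

The stream defines a simple graph $G=(V,E)$ with weights $w_e\in\{1,\dots,W\}$, where $W\le\poly(n)$. As in \cite{KLM14}, a deletion names the weight of the deleted edge. Every pass of our algorithms computes a linear sketch of the indicator vector of $E$, indexed by (vertex pair, weight). We identify subgraphs with their edge sets.

The notation $\tO$ hides $\plog n$ factors whose exponents do not depend on $k$ or $p$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-a}$ for any desired constant $a$. We write $c$ for a sufficiently large constant, and we take union bounds over $\poly(n)$ such events without comment. We assume $k\le\lceil\log_2n\rceil$, since a larger $k$ changes $n^{1/k}$ by at most a factor of $2$. We also assume $p\le n$, since otherwise the whole graph can be stored.

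A \emph{potential} is a function $\phi:V\to\R$. Its \emph{slope} on an edge $e=\{u,v\}$ is $|\phi(u)-\phi(v)|/w_e$. We say that $\phi$ \emph{violates} $e$ if this slope exceeds $1$, and that $\phi$ is \emph{feasible} on $H$ if it violates no edge of $H$. In an unweighted graph, $H$ \emph{$\sigma$-spans} the edge $\{u,v\}$ if $\dist_H(u,v)\le\sigma$. A subgraph that $\sigma$-spans every edge is a $\sigma$-spanner.

\subsection{Sampling from a Sketch}

A \emph{$q$-sample} of a set contains each element independently with probability $q$. We call $X\subseteq E$ \emph{explicit} if, at the start of a pass, the memory holds a test that decides for any edge of $G$ whether it belongs to $X$. For example, the edges violated by a stored potential form an explicit set. The following standard consequence of $\ell_0$-sampling is proved in Appendix~\ref{app:sample}.

\begin{lemma}[Sampling]\label{lem:sample}
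Let $X$ be explicit and $M\ge1$. In one pass and $\tO(M)$ space we can obtain $|X|$ and, if $X\neq\emptyset$, a uniformly random element of $X$ and a $q$-sample of $X$ for any $q\le\min\{1,M/|X|\}$. In particular we can recover $X$ if $|X|\le M$. The error in total variation is an arbitrarily small inverse polynomial in $n$.
\end{lemma}

We ignore this error from now on. Different uses of the lemma have independent randomness.

\subsection{Spread Distributions and Limited Independence}

The next two tools are needed only in Section~\ref{sec:opt}. A random subset $A$ of a finite set $X$ is \emph{$\kappa$-spread} if $\Pr[J\subseteq A]\le\kappa^{|J|}$ for all $J\subseteq X$. We use a weak form of the spread lemma of \cite{ALWZ21,FKNP21}, proved in Appendix~\ref{app:spread}.

\begin{lemma}[Spread Sets Survive Sampling]\label{lem:spread}
Let $A$ be $\kappa$-spread, with $|A|\le m$ always. If $q\ge\min\{1,c\,m\kappa\log n\}$, then w.h.p.\ a $q$-sample of $X$ contains some set in the support of $A$.
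\end{lemma}

\begin{lemma}[\cite{BR94}]\label{lem:BR}
Let $h\ge4$ be even, and let $Z$ be a sum of $h$-wise independent random variables in $[0,1]$, with $\E Z=\mu$. Then $\Pr[|Z-\mu|\ge x]\le8\big((h\mu+h^2)/x^2\big)^{h/2}$ for every $x>0$.
\end{lemma}

\section{Algorithm Overview}\label{sec:overview}

\subsection{Averaging Potentials}

Distances from $s$ in a subgraph form a potential. If this potential has slope at most $1+\epsilon$ on every edge of $G$, then the subgraph contains $(1+\epsilon)$-approximate shortest paths. It is enough for the \emph{average} of several such potentials to have small slope.

The algorithm of \cite{AHS25} computes one potential per pass. With about $n^{1+1/k}$ space, it ensures that each edge is violated about $k$ times in total. It also keeps an $O(k)$-spanner, so each violation has slope $O(k)$. The total excess slope of an edge is therefore $O(k^2)$, and $O(k^2/\epsilon)$ passes average it away. We improve neither of these two factors of $k$. We show instead that they can be added rather than multiplied.

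\subsection{Few Steep Edges}

Suppose that $G$ is unweighted and $\Delta$-regular, and sample edges at rate $q\approx1/\Delta$. A potential has $n$ degrees of freedom. A union bound therefore only shows that a potential feasible on the sample violates $\tO(n/q)=\tO(n\Delta)$ edges, which says nothing.

Now also connect each vertex to one of $\tO(n/\Delta)$ random centers. Up to an additive error of $1$, a feasible potential is determined by its values at the centers. The union bound now runs over only $\tO(n/\Delta)$ degrees of freedom, and it shows that just $\tO(n)$ edges have slope above $5$.

These steep edges depend on the potential, but they are few enough to be recovered in the next pass and kept from then on. Each edge is then steep at most once. Its total excess slope is $O(k)$ from that one round, plus $O(1)$ from each of at most $k$ other rounds.

\subsection{Learning a Clustering}

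Routing through centers loses a constant factor in stretch, so Theorem~\ref{thm:opt} needs another idea. The Baswana--Sen algorithm grows clusters of radius up to $k-1$, and keeps one edge from a vertex to each of its adjacent clusters at the appropriate level. Growing the clusters takes one pass per level. However, the final cluster labels have only $\tO(n)$ bits, which is far below our space budget. So we do not grow the clusters. We search over all labelings for one that performs well on a random sample of edges.

Labels alone do not supply the short paths inside the clusters. The main step is to show that a good labeling exists for which these paths are already present in a random subgraph.

\section{Iterative Shortest Path Construction}\label{sec:sssp}

We first state the primitive that is developed in Section~\ref{sec:degree}.

\begin{theorem}[Degree Sampling]\label{thm:degree}
Let $G$ be unweighted and $b\ge1$. The procedure $\degsample(G,b)$ makes one pass, uses $\tO(nb)$ space, and returns $H\subseteq G$ such that w.h.p.:
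\begin{enumerate}
\item[(a)] every potential that is feasible on $H$ has slope greater than $5$ on only $\tO(n/b)$ edges of $G$;
\item[(b)] for every integer $t\ge1$, all but $\tO(n^{1+1/t}/b)$ edges of $G$ are $(6t-1)$-spanned by $H$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Run $\degsample(G,n^{1/k})$ and let $t=\lceil k/2\rceil$, so that $6t-1\le3k+2$. The edges that are not $(6t-1)$-spanned by $H$ form an explicit set of size $\tO(n^{1+2/k}/n^{1/k})$. Recover them in the second pass and add them to $H$.
\end{proof}

Now let $G$ be weighted. Split its edges into $O(\log n)$ classes with weights in $[2^i,2^{i+1})$. Run the two passes above on all classes in parallel, treating each as unweighted, and let $H_0$ be the union of the outputs. Call an edge \emph{steep} for $\phi$ if the slope of $\phi$ on it exceeds $10$. W.h.p.\ the following hold.
\begin{enumerate}
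\item[(P1)] $H_0$ is a spanner of stretch at most $2(3k+2)\le10k$. Hence every potential feasible on $H_0$ has slope at most $10k$ on every edge of $G$.
\item[(P2)] Every potential feasible on $H_0$ has $\tO(n)$ steep edges.
\end{enumerate}
For (P2), apply Theorem~\ref{thm:degree}(a) to $\phi/2^{i+1}$ in class $i$. All but $\tO(n)$ edges $e=\{u,v\}$ of this class satisfy $|\phi(u)-\phi(v)|\le5\cdot2^{i+1}\le10w_e$.

The following procedure makes $R$ further passes. We leave the choice of potential in Step~3 open for now. Let $L=n\ln(nW+1)+c\ln n$ and $M=RLn^{1/k}$.

\begin{framed}
\noindent\textbf{Streaming Potential Refinement}

\medskip\noindent$\refine(G,H_0,R)$: Set $H=H_0$. For $i=1,\dots,R$, let $E_\ell(i)$ be the set of edges violated by at least $\ell$ of $\phi_1,\dots,\phi_{i-1}$, and do the following. Steps 1 and 2 share one pass.
\begin{enumerate}
\item If $i>1$, recover all edges that are steep for $\phi_{i-1}$ and add them permanently to $H$.
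\item For each $\ell\in\{0,\dots,k\}$, take a $\min\{1,M/|E_\ell(i)|\}$-sample of $E_\ell(i)$. Let $G_i$ be the union of $H$ and these samples.
\item Choose and store a potential $\phi_i:V\to\{0,\dots,nW\}$ that is feasible on $G_i$. Discard the samples.
\end{enumerate}
\end{framed}

All sets used here are explicit, because the earlier potentials are stored. By (P2), Step~1 succeeds and adds $\tO(n)$ edges. The total space is $\tO(Rn^{1+1/k})$.

\begin{lemma}\label{lem:average}
For any rule of choice in Step~3, w.h.p.\ the average $\bar\phi=\frac1R\sum_i\phi_i$ has slope at most $1+19k/R$ on every edge of $G$.
\end{lemma}

\begin{proof}
We first show that no edge is violated more than $k$ times. Fix $i$ and $\ell\le k$, and condition on the earlier rounds. Suppose a fixed potential violates more than an $L/M$ fraction of $E_\ell(i)$. The probability that it violates no sampled edge is at most $e^{-L}$. There are $(nW+1)^n$ candidates for $\phi_i$, so w.h.p.\ $\phi_i$ violates at most $(L/M)|E_\ell(i)|$ edges of $E_\ell(i)$.

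Let $E_\ell\supseteq E_\ell(i)$ be the set of edges violated at least $\ell$ times in the whole run. Every edge of $E_{\ell+1}$ is violated in some round $i$ in which it belongs to $E_\ell(i)$. Hence
\[
|E_{\ell+1}|\le\frac{RL}{M}\,|E_\ell|=n^{-1/k}|E_\ell|.
\]
Since $|E_0|\le n^2$, we get $|E_k|\le n\le M$. So $E_k(i)\subseteq G_i$ in every round, and an edge that has been violated $k$ times is never violated again.

Next, an edge that is steep for $\phi_i$ lies in $G_j$ for every $j>i$. It is therefore steep in at most one round, and by (P1) its slope in that round is at most $10k$. In at most $k$ other rounds its slope lies in $(1,10]$, and in the remaining rounds it is at most $1$. Its slopes thus sum to at most $R+9k+10k$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $H_0$ in two passes. If $p=2$, output a shortest path tree of $H_0$, which suffices by (P1).

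Otherwise run $\refine$ with $R=p-2\ge p/3$. Every $G_i$ contains $H_0$, so it has the same connected components as $G$. In Step~3, let $\phi_i(v)=\dist_{G_i}(s,v)$ on the component of $s$, and $\phi_i(v)=0$ elsewhere. Also store a shortest path tree $T_i$ of $G_i$ rooted at $s$. At the end, output a shortest path tree $T$ of $\bigcup_iT_i$. For every $v$ in the component of $s$,
\[
\dist_T(s,v)\le\min_i\phi_i(v)\le\bar\phi(v)-\bar\phi(s)\le\Big(1+\frac{19k}{R}\Big)\dist_G(s,v).
\]
The last step sums Lemma~\ref{lem:average} along a shortest path of $G$. Finally, $19k/R\le57k/p$, and every step takes polynomial time.
\end{proof}

\section{Streaming Degree Sampling}\label{sec:degree}

\begin{framed}
\noindent\textbf{Single Pass Degree Sampling}

\medskip\noindent$\degsample(G,b)$:
\begin{enumerate}
\item Before the pass, choose a set of \emph{centers} $\Gamma_j$ for each $j\in\{0,\dots,\lfloor\log_2n\rfloor\}$. It is a $\min\{1,c\log n/2^j\}$-sample of $V$.
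\item For each $v$ and $j$, find an edge from $v$ to a vertex $\gamma_j(v)\in\Gamma_j$, if there is one.
\item For each $v$, take a $\min\{1,b/\deg(v)\}$-sample of the edges at $v$.
\item Output the set $H$ of all edges found in Steps 2 and 3.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
By Lemma~\ref{lem:sample}, Steps 2 and 3 run in the same pass and use $\tO(b)$ space per vertex. The degrees need not be known in advance.

Say that an edge has \emph{scale} $j$ if the smaller degree of its endpoints lies in $[2^j,2^{j+1})$. There are $O(\log n)$ scales, so it suffices to prove both claims for the edges of one scale $j$. Write $\Gamma=\Gamma_j$ and $\gamma=\gamma_j$. W.h.p., every vertex of degree at least $2^j$ has a neighbor in $\Gamma$, and
\[
|\Gamma|\le N:=2c\,n\log n/2^j.
\]
Note that $N\ge\log n$. Condition on such an outcome of Steps 1 and 2.

Call an edge \emph{sampled} if one of its endpoints selects it in Step~3. Let $q=b/2^{j+1}$. If $q\ge1$, all edges of scale $j$ are in $H$ and there is nothing to prove. Otherwise they are sampled independently, each with probability at least $q$, and
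\begin{equation}\label{eq:ratio}
N/q=O(n\log n/b).
\end{equation}
If an edge $\{u,v\}$ of scale $j$ is sampled, then
\begin{equation}\label{eq:three}
\dist_H(\gamma(u),\gamma(v))\le3.
\end{equation}

\paragraph{Part (a).}
Define the \emph{pattern} of a potential $\phi$ to be
\[
P(\phi)=\{(x,y)\in\Gamma^2:\ |\phi(x)-\phi(y)|>3\}.
\]
It is determined by the relative order, including ties, of the $2|\Gamma|$ numbers $\phi(x)$ and $\phi(x)+3$ for $x\in\Gamma$. So there are at most $(2|\Gamma|)^{2|\Gamma|}=e^{O(N\log n)}$ patterns.

For a pattern $P$, let $E_P$ be the set of edges $\{u,v\}$ of scale $j$ with $(\gamma(u),\gamma(v))\in P$. The probability that no edge of $E_P$ is sampled is at most $e^{-q|E_P|}$. By a union bound over patterns, w.h.p.\ every $E_P$ without a sampled edge has size $O(N\log n/q)$. This is $\tO(n/b)$ by \eqref{eq:ratio}.

Now let $\phi$ be any potential feasible on $H$. By \eqref{eq:three}, $E_{P(\phi)}$ has no sampled edge. Moreover $|\phi(u)-\phi(\gamma(u))|\le1$ whenever $\gamma(u)$ is defined. So every edge of scale $j$ with slope greater than $5$ belongs to $E_{P(\phi)}$, which proves (a).

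\paragraph{Part (b).}
We may assume $t\le n$. Examine the edges of scale $j$ in a fixed order, while building a graph $Q$ on $\Gamma$ that is initially empty. Call $\{u,v\}$ \emph{critical} if $\dist_Q(\gamma(u),\gamma(v))>2t-1$ when it is examined. Only then reveal whether it is sampled, and if it is, add $\{\gamma(u),\gamma(v)\}$ to $Q$.

The graph $Q$ has no cycle of length at most $2t$. By the Moore bound it has at most $2|\Gamma|^{1+1/t}\le2Nn^{1/t}$ edges. Given the past, each critical edge enlarges $Q$ with probability at least $q$. By a Chernoff bound, w.h.p.\ there are only $O(Nn^{1/t}/q)=\tO(n^{1+1/t}/b)$ critical edges. If $\{u,v\}$ is not critical, then \eqref{eq:three} gives
\[
\dist_H(u,v)\le1+3(2t-1)+1=6t-1.\qedhere
\]
\end{proof}

\section{Spanners of Optimal Stretch}\label{sec:opt}

In this section $G$ is unweighted, and \emph{spans} means $(2k-1)$-spans. Let
\[
d=\lceil n^{1/k}\rceil\ge2,\qquad C=d^{1/5}.
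\]
Our space budget is $\tO(nd)$. The main task is to handle a graph that exceeds this budget by a factor of $C$.

\begin{theorem}\label{thm:learn}
There is a bound $M=\tO(nd)$ such that the following holds. Given an explicit set $F\subseteq E$ with $|F|\le2ndC$, the procedure $\learn(F)$ makes three passes and uses $\tO(nd)$ space. W.h.p.\ it returns a set of at most $M$ edges of $F$ that spans all but $M$ edges of $F$.
\end{theorem}

\subsection{Labelings and the Learning Procedure}

The procedure begins by sampling two subgraphs $H$ and $H'$ of $F$. Let $F'$ be the set of edges of $F$ that $H\cup H'$ does not span. Two edges $\{v,u\}$ and $\{v,u'\}$ are \emph{close} if $\dist_H(u,u')\le2k-2$. In particular, every edge is close to itself. Let $T(e)$ be the set of edges of $F$ that are close to $e$. Then $H$ together with any one edge of $T(e)$ spans $e$.

A \emph{labeling} $\lambda$ gives each vertex $v$ a level $\ell(v)\in\{0,\dots,k-1\}$ and labels $z_0(v),\dots,z_{k-1}(v)\in V$. There are $e^{O(nk\log n)}$ labelings. The \emph{owner} of an edge is its endpoint of lower level, with ties broken by vertex index. If $v$ owns $\{v,u\}$, the \emph{key} of this edge is $(v,z_{\ell(v)}(u))$. The keys partition $F'$ into \emph{groups}. A \emph{conflict} is a pair of edges that lie in the same group and are not close.

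We want few groups and few conflicts, and we measure both by quantities that can be estimated from samples. For $e\in F'$, let $a_\lambda(e)\ge1$ be the number of edges in its group that are close to it. For $X\subseteq F$, define
\begin{align*}
f_\lambda(X)&=\sum_{e\in X\cap F'}\frac1{a_\lambda(e)},\\
\nu_\lambda(X)&=\text{the largest number of pairwise disjoint conflicts inside }X\cap F'.
\end{align*}
Each group contributes at least $1$ to $f_\lambda(F)$, so there are at most $f_\lambda(F)$ groups. In Step~4 below, $M_0=\tO(nd)$ is the bound supplied by Lemma~\ref{lem:erm}.

\begin{framed}
\noindent\textbf{Streaming Cluster Learning}

\medskip\noindent$\learn(F)$:
\begin{enumerate}
\item (First pass.) Take four independent samples of $F$: $H$ at rate $\min\{1,10ck\log n/C\}$, $H'$ at rate $1/C$, $S_1$ at rate $1/C^2$, and $S_2$ at rate $1/C$.
\item (Second pass.) Recover $T(e)$ for every $e\in S_1\cap F'$.
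\item Find a labeling $\lambda$ that minimizes $f_\lambda(S_1)+\nu_\lambda(S_2)$.
\item (Third pass.) Do the following $c\log n$ times in parallel. Hash the keys into at least $2M_0$ and at most $4M_0$ buckets with a pairwise independent function. From each bucket, draw a uniformly random edge of $F'$ whose key lies in it.
\item Output $H$, $H'$, and the edges drawn in Step 4.
\end{enumerate}
\end{framed}

\paragraph{Implementation.}
The four samples have size $\tO(nd)$, and w.h.p.\ $|S_1|=O(nd/C)$. Given $H$, w.h.p.\ the sample $H'$ meets every set $T(e)$ of size at least $cC\log n$, and in that case $e\notin F'$. Hence $|T(e)|<cC\log n$ for all $e\in F'$. These sets are explicit after the first pass, so Step~2 uses $\tO(nd)$ space. The objective in Step~3 depends only on the stored edges. It can be minimized in $\tO(nd)$ space by enumerating labelings and families of disjoint conflicts. Step~4 uses Lemma~\ref{lem:sample} on $\tO(nd)$ explicit sets.

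\subsection{Existence of a Good Labeling}

\begin{lemma}\label{lem:exists}
W.h.p.\ over $H$ and $H'$, there is a labeling $\lambda^*$ with $O(nd\log n)$ groups under which only $O(nd/C)$ edges belong to a conflict.
\end{lemma}

\begin{proof}
We use a variant of the Baswana--Sen clustering of $F$ in which all balls at a given level have the same size. It appears only in the analysis.

\paragraph{Balls and walks.}
Let $V_0=V$ and $B_0(v)=\{v\}$. Given $V_r$ and the sets $B_r(\cdot)$, define for $v\in V_r$
\[
U_r(v)=\bigcup\big\{B_r(u):\ u\in V_r,\ \{v,u\}\in F\big\}.
\]
If $r\le k-2$, let $V_{r+1}=\{v\in V_r:|U_r(v)|\ge d^{r+1}\}$. For $v\in V_{r+1}$, let $B_{r+1}(v)$ be any subset of $U_r(v)$ of size exactly $d^{r+1}$. Let $\ell(v)$ be the largest $r\le k-1$ with $v\in V_r$. Then
\begin{equation}\label{eq:union}
|U_{\ell(v)}(v)|\le d^{\ell(v)+1},
\end{equation}
where for $\ell(v)=k-1$ we use $n\le d^k$.

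For $u\in V_r$ and $z\in B_r(u)$, induction on $r$ gives a walk $u=x_0,x_1,\dots,x_r=z$ in $F$ with $x_j\in V_{r-j}$ and $z\in B_{r-j}(x_j)$ for all $j$. Fix one such walk and call it $P_r(u,z)$. None of these choices depends on the samples.

We claim that for every set of edges $J$ and every $i\ge1$,
\begin{equation}\label{eq:count}
\#\Big\{z:\ \big|J\cap\big(P_r(u,z)\cup P_r(u',z)\big)\big|\ge i\ \text{ for some }u,u'\Big\}\le4|J|\,d^{\,r-\lceil i/2\rceil}.
\end{equation}
Indeed, for such a $z$, some edge of $J$ is the $j$th edge of one of the two walks, with $j\ge\lceil i/2\rceil$. Then $z\in B_{r-j}(x)$ for an endpoint $x$ of that edge. This leaves at most $2|J|\sum_{j\ge\lceil i/2\rceil}d^{r-j}$ possibilities for $z$, and $d\ge2$.

\paragraph{Similar vertices are near each other in $H$.}
Call $u,u'\in V_r$ \emph{$r$-similar} if $|B_r(u)\cap B_r(u')|\ge d^r/C^3$. For such a pair, choose $z$ uniformly from the intersection and let $A=P_r(u,z)\cup P_r(u',z)$. By \eqref{eq:count} and $d=C^5$, every $J$ of size $i\ge1$ satisfies
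\[
\Pr[J\subseteq A]\le4i\,C^{\,3-5\lceil i/2\rceil}\le(5/C)^i.
\]
Here we used $3-5\lceil i/2\rceil\le-i$. Since $|A|\le2k$, Lemma~\ref{lem:spread} applies to $H$. So w.h.p.
\begin{equation}\label{eq:similar}
\dist_H(u,u')\le2r\le2k-2\quad\text{for all $r$ and all $r$-similar pairs }u,u'.
\end{equation}

\paragraph{Edges with many foreign labels are spanned by $H$.}
Let $e=\{v,u\}\in F$ have owner $v$, and let $r=\ell(v)$, so that $u\in V_r$. Call $z\in B_r(u)$ \emph{foreign} for $e$ if $z\in B_r(u_z)$ for some $u_z\in V_r$ that is a neighbor of $v$ in $F$ and is not $r$-similar to $u$. Fix one such $u_z$ for each foreign $z$.

Suppose that at least $d^r/C^2$ elements are foreign for $e$. Choose one of them uniformly, and let
\[
A=P_r(u,z)\cup P_r(u_z,z)\cup\big\{\{u_z,v\}\big\}.
\]
This set contains a walk from $u$ to $v$ of length $2r+1\le2k-1$. We check that it is $(5/C)$-spread. A given vertex equals $u_z$ for fewer than $d^r/C^3$ values of $z$, because it must be dissimilar to $u$. So a given edge equals $\{u_z,v\}$ with probability at most $1/C$. By \eqref{eq:count}, it lies on one of the two walks with probability at most $4/C^3$. This handles $|J|=1$. If $|J|=i\ge2$ and $J\subseteq A$, then at least $i-1$ edges of $J$ lie on the two walks. So \eqref{eq:count} gives
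\[
\Pr[J\subseteq A]\le4i\,C^{\,2-5\lceil(i-1)/2\rceil}\le(5/C)^i.
\]
Indeed, the exponent is $-3$ for $i=2$, and it is at most $2-5(i-1)/2\le-i$ for $i\ge3$.

By Lemma~\ref{lem:spread}, $H$ spans $e$ w.h.p. Therefore, w.h.p.,
\begin{equation}\label{eq:foreign}
\text{for every }e\in F',\text{ less than a $1/C^2$ fraction of }B_r(u)\text{ is foreign for }e.
\end{equation}

\paragraph{Choosing the labels.}
Fix $H$ and $H'$ satisfying \eqref{eq:similar} and \eqref{eq:foreign}. We keep the levels $\ell(v)$ and choose labels by min-hashing \cite{Bro97}. Give the vertices independent uniform ranks in $[0,1]$. For $u\in V_r$, let $z_r(u)$ be the element of $B_r(u)$ of least rank. The other labels appear in no key and are arbitrary.

Let $r=\ell(v)$, and call a rank \emph{small} if it is at most $3\ln n/d^r$. By \eqref{eq:union}, the expected number of elements of $U_r(v)$ with small rank is at most $3d\ln n$. Each set $B_r(u)$ has no small rank with probability at most $n^{-3}$. So the edges owned by $v$ have at most $3d\ln n+1$ distinct keys in expectation.

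Next let $e=\{v,u\}\in F'$ have owner $v$, and suppose that $z_r(u)$ is not foreign for $e$. Every edge $\{v,u'\}$ in the group of $e$ has $u'\in V_r$ and $z_r(u)=z_r(u')\in B_r(u')$. Thus $u'$ is $r$-similar to $u$, and by \eqref{eq:similar} the two edges are close. So $e$ belongs to no conflict. Since $z_r(u)$ is uniform in $B_r(u)$, \eqref{eq:foreign} bounds the expected number of edges in conflicts by $|F|/C^2\le2nd/C$.

By Markov's inequality, some choice of ranks keeps both the number of groups and the number of edges in conflicts within three times these expectations.
\end{proof}

\subsection{Correctness of the Learning Procedure}

\begin{lemma}\label{lem:erm}
W.h.p., the labeling chosen in Step~3 satisfies $f_\lambda(F)+\nu_\lambda(F)\le M_0$, for a fixed bound $M_0=\tO(nd)$.
\end{lemma}

\begin{proof}
Condition on $H$ and $H'$, and fix $\lambda^*$ as in Lemma~\ref{lem:exists}. For an edge in no conflict, $a_{\lambda^*}(e)$ is the size of its group. So $f_{\lambda^*}(F)$ is at most the number of groups plus the number of edges in conflicts, which is $O(nd\log n)$. Also, $\nu_{\lambda^*}(S_2)$ is at most the number of edges of $S_2$ that belong to a conflict, and this number has mean $O(nd/C^2)$. By Chernoff bounds, w.h.p.
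\begin{equation}\label{eq:star}
f_{\lambda^*}(S_1)+\nu_{\lambda^*}(S_2)=O(nd\log n/C^2).
\end{equation}

Now fix any labeling $\lambda$. The quantity $f_\lambda(S_1)$ is a sum of independent terms in $[0,1]$, with mean $f_\lambda(F)/C^2$. Fix also $\nu_\lambda(F)$ pairwise disjoint conflicts. Each of them lies inside $S_2$ with probability $1/C^2$, independently of the others, and $\nu_\lambda(S_2)$ is at least the number that do. In either case, a sum with mean $\mu$ falls below $\mu/2$ with probability at most $e^{-\mu/8}$. By a union bound, w.h.p.\ every labeling satisfies
\[
f_\lambda(F)+\nu_\lambda(F)\le2C^2\big(f_\lambda(S_1)+\nu_\lambda(S_2)\big)+O(C^2nk\log n).
\]
For the minimizer in Step~3, the right side is $\tO(nd)$ by \eqref{eq:star} and $C^2\le d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
We have checked the space bound, which also bounds the size of the output. Call $e\in F'$ \emph{typical} if at least half of its group is close to it.

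Consider a group $Y$, and take a largest family of disjoint conflicts in it, of size $\nu_Y$. The edges of $Y$ outside this family are pairwise close. If $|Y|\ge4\nu_Y$, they make up at least half of $Y$, so they are all typical. In every case, then, $Y$ has at most $4\nu_Y$ edges that are not typical. By Lemma~\ref{lem:erm}, there are at most $4M_0$ such edges in total.

Let $e$ be typical. There are at most $M_0$ groups. So in each repetition of Step~4, with probability at least $1/2$ no other group shares the bucket of $e$. In that case the edge drawn from this bucket is close to $e$ with probability at least $1/2$. Hence w.h.p.\ the output spans every typical edge. It spans $F\setminus F'$ by definition.
\end{proof}

\subsection{Removing the Density Assumption}

We apply $\learn$ to random subsets of the edges that are not yet spanned. Its output has a short description, so by Occam's razor \cite{BEHW87} it also spans most of the edges that it never saw.

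\begin{lemma}\label{lem:boost}
Let $Y\subseteq E$ be explicit, and let $y\ge|Y|$ be known. In three passes and $\tO(nd)$ space, we can find a subgraph that w.h.p.\ spans all but $\tO(nd+y/C)$ edges of $Y$.
\end{lemma}

\begin{proof}
Let $\rho$ be the largest number of the form $2^{-j}$, $j\ge0$, that is at most $ndC/y$. Let $M$ be as in Theorem~\ref{thm:learn}, and let $h=2\lceil(M+c)\log_2n\rceil$. Select each vertex pair with probability $\rho$ using an $h$-wise independent hash function, which takes $\tO(nd)$ bits to store. The set $F$ of selected edges of $Y$ is explicit. By Lemma~\ref{lem:BR}, applied with a large constant in place of $h$, we have $|F|\le2ndC$ w.h.p. We return $\learn(F)$.

For a set $K$ of at most $M$ edges, let $Y_K$ be the set of edges of $Y$ that $K$ does not span. If $\mu=\rho|Y_K|\ge32h$, then $M\le\mu/2$, and Lemma~\ref{lem:BR} gives
\[
\Pr\big[|Y_K\cap F|\le M\big]\le8(8h/\mu)^{h/2}\le8\cdot2^{-h}.
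\]
There are at most $n^{2M}$ choices of $K$. So w.h.p., every $K$ with $|Y_K\cap F|\le M$ satisfies $|Y_K|<32h/\rho=\tO(nd+y/C)$. By Theorem~\ref{thm:learn}, the returned subgraph is such a $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
For $k<30$, use the algorithm of \cite[Theorem 26]{FWY20}. It computes a $(2k-1)$-spanner from a dynamic stream in $\tO(n^{1+1/k})$ space and $\lfloor k/2\rfloor+1\le15$ passes.

For $k\ge30$, let $t=\lfloor k/3\rfloor\ge10$. Then $6t-1\le2k-1$ and $k/t\le3+2/t\le16/5$. In the first pass, compute $K=\degsample(G,d)$. By Theorem~\ref{thm:degree}(b), the number of edges that $K$ does not span is
\[
\tO(n^{1+1/t}/d)\le\tO(nd^{11/5})=\tO(ndC^6).
\]
These edges form an explicit set. Apply Lemma~\ref{lem:boost} to it, add the result to $K$, and repeat. After the $i$th application, for $i\le6$, only $\tO(ndC^{6-i})$ edges are not spanned. After the sixth, recover the remaining $\tO(nd)$ edges in one more pass and add them to $K$. Now $K$ spans every edge, and we have made $1+6\cdot3+1=20$ passes.
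\end{proof}

\section{Weighted Spanners and Transshipment}\label{sec:ext}

Theorems~\ref{thm:two} and~\ref{thm:opt} extend to weighted graphs in the usual way. For $\epsilon\in(0,1]$, split the edges into $O(\log W/\epsilon)$ classes within which weights differ by a factor of at most $1+\epsilon$, and take the union of the spanners of the classes. The number of passes is unchanged. The stretch is multiplied by $1+\epsilon$, and the space by the number of classes.

Theorem~\ref{thm:main} extends to \emph{transshipment}, or uncapacitated minimum cost flow. We are given polynomially bounded demands $\chi\in\mathbb Z^V$ that sum to zero on each component, and we seek a flow $g$ that meets them and minimizes $\sum_ew_e|g_e|$. By duality, the optimal cost $\mathrm{OPT}(G)$ is the maximum of $\chi^\top\phi$ over potentials feasible on $G$. Since the weights are integers, some optimal potential is integral. After a shift on each component, it takes values in $\{0,\dots,nW\}$.

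In Step~3 of $\refine$, let $\phi_i$ be such an optimal potential for $G_i$. Also compute an optimal flow in $G_i$, and keep the cheapest flow seen so far. By Lemma~\ref{lem:average}, $\bar\phi/(1+19k/R)$ is feasible on $G$, so
\[
\min_i\mathrm{OPT}(G_i)\le\chi^\top\bar\phi\le\Big(1+\frac{19k}{R}\Big)\mathrm{OPT}(G).
\]
Thus a $(1+\epsilon)$-approximate transshipment can be found in $O(k/\epsilon)$ passes over a dynamic stream and $\tO(n^{1+1/k}/\epsilon)$ space.

\appendix

\section{Sampling from a Sketch}\label{app:sample}

We use the $\ell_0$-sampler of \cite{JST11}. For a nonzero vector with $\poly(n)$ polynomially bounded integer entries, it is a linear sketch that uses $\plog n$ bits, including its randomness. Its output is within total variation distance $n^{-a}$ of a uniformly random nonzero coordinate, for any desired constant $a$.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
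Discard the updates that fail the membership test for $X$. An edge's insertions and deletions are treated alike, so the remaining updates sum to the indicator vector of $X$. A counter gives $|X|$, and one $\ell_0$-sampler gives a uniform element.

Let $M'=\lceil2M+c\log n\rceil$, and run $O(M'\log n)$ further independent samplers. While fewer than $\min\{M',|X|\}$ distinct elements have appeared, each sampler returns a new one with probability at least $1/M'$. More precisely, after $j$ distinct elements this probability is at least $1-j/\min\{M',|X|\}$. By the coupon collector bound, w.h.p.\ the samplers return at least $\min\{M',|X|\}$ distinct elements.

After the pass, draw $Z$ from the binomial distribution with parameters $|X|$ and $q$. Since $q|X|\le M$, we have $Z\le M'$ w.h.p. Output the first $Z$ distinct elements returned. In an unlimited sequence of independent uniform draws, these would form a uniformly random subset of size $Z$, which is a $q$-sample. Our output agrees with that one w.h.p.
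\end{proof}

\section{Spread Distributions}\label{app:spread}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
This is the standard second moment argument. The case $q=1$ is trivial, so assume that $q_0=m\kappa$ satisfies $c\,q_0\log n\le q<1$. Let $S$ be a $q_0$-sample of $X$, and define
\[
Z=\sum_{I\subseteq X}\Pr[A=I]\;q_0^{-|I|}\;\mathbf 1[I\subseteq S].
\]
Then $\E Z=1$. If $A'$ is an independent copy of $A$, then
\[
\E Z^2=\E\,q_0^{-|A\cap A'|}\le\E_A\sum_{J\subseteq A}q_0^{-|J|}\Pr[J\subseteq A']\le\Big(1+\frac{\kappa}{q_0}\Big)^m\le e.
\]
By the Cauchy--Schwarz inequality, $\Pr[Z>0]\ge1/e$. When $Z>0$, the sample $S$ contains a set in the support of $A$. Finally, a $q$-sample can be coupled to contain the union of $\lfloor c\log n\rfloor$ independent $q_0$-samples, and w.h.p.\ one of them succeeds.
\end{proof}

\end{document}
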